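\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\mc}{\mathcal}
\newcommand{\sD}{\mathsf D}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1: #2.}\ }

\begin{document}
\title{Exact asymptotics of correlations for the circular Riesz gas}
\author{Claude}
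\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the large-distance behavior of correlations in the circular Riesz gas with exponent $-1<s<1$, at every temperature and uniformly in the number of particles. The covariance of two gaps at distance $d$ is $-\kappa d^{s-2}$, periodized, up to a power-saving error, with an explicit constant $\kappa$. For general local functions of the gaps, $\kappa$ is multiplied by their responses to a change of density. For $0<s<1$, this replaces Boursier's upper bound $d^{s-2+\ve}$ by an equivalent. For $s=0$, it proves Dyson's formula for the covariance of level spacings at every $\beta>0$. For $0<s<1$, we also prove that the truncated pair correlation function is asymptotic to $-\kappa|x|^{s-2}$. The proof applies weighted energy estimates and Fourier splitting to the parabolic Helffer--Sj\"ostrand equation.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
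\tableofcontents

\section{Introduction}

\subsection{The circular Riesz gas}
Fix $s\in(-1,1)$ and $J>0$, and let $\alpha=1+s\in(0,2)$. We work in microscopic units, with $N\geq2$ particles on the circle $\T_N=\R/N\Z$. The pair potential is the even function $V$ on $\T_N$, unique up to a constant, such that
\begin{equation}\label{eq:V}
V''(x)=J\sum_{l\in\Z}|x+lN|^{-2-s}\qquad(x\neq0).
\end{equation}
A configuration is an increasing sequence $(z_i)_{i\in\Z}$ with $z_{i+N}=z_i+N$, taken modulo common translations by $N\Z$. Its gaps are $y_i=z_{i+1}-z_i$. On the set $\Omega$ of configurations, the circular Riesz gas is the probability measure
\[
\dd\PP_N\propto e^{-H}\dd z_1\cdots\dd z_N,\qquad H=\sum_{1\leq i<j\leq N}V(z_j-z_i).
\]
For $0<s<1$ and $J=2\beta s(s+1)$, this is the gas of \cite{Bou21,Bou22} at inverse temperature $\beta$. For $s=0$, it is the circular $\beta$-ensemble with $\beta=J$. For $s<0$, the potential is locally a multiple of $-|x|^{|s|}$, as in \cite{Pei26}.

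\subsection{The harmonic prediction}
At the equally spaced configuration, the Hessian of $H$ acts on long waves by the multiplier
\[
\omega(k)=J\int_\R\frac{1-\cos kx}{|x|^{1+\alpha}}\dd x=\frac{\pi J\,|k|^\alpha}{\Gamma(1+\alpha)\sin(\pi\alpha/2)}.
\]
If the energy were quadratic, the gaps would have spectral density $k^2/\omega(k)$ near $k=0$. This singularity produces the covariance tail
\begin{equation}\label{eq:K}
K_N(d)=-\kappa\sum_{l\in\Z}|d+lN|^{s-2},\qquad \kappa=\frac{s(1-s^2)\cot(\pi s/2)}{2\pi J},
\end{equation}
where $\kappa=1/(\pi^2J)$ for $s=0$. The constant $\kappa$ is positive. For $0<s<1$, it equals $(1-s)\cot(\pi s/2)/(4\pi\beta)$.

At a fixed temperature, the gaps fluctuate at order one, so the energy is far from quadratic. We show that \eqref{eq:K} is nevertheless exact.

\subsection{Main results}
For $F:(0,\infty)^m\to\R$, write $F_j=F(y_j,\ldots,y_{j+m-1})$. The \emph{susceptibility} of $F$ is
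\begin{equation}\label{eq:chi}
\chi_N(F)=\E\Bigl[\sum_{i=0}^{m-1}y_i\,\partial_{y_i}F_0\Bigr]+s\,\Cov[F_0,H].
\end{equation}
By scaling, this is the derivative at $\lambda=1$ of the mean of $F_0$ for $N$ particles on a circle of length $\lambda N$. For the gap itself, cyclic symmetry gives $\Cov[y_0,H]=0$, so the susceptibility is $1$. Given $q\geq1$, let
\[
[F]_d=\|(\nabla F)_0\|_2+d^{-q}\|(\nabla F)_0\|_4,
\]
where the norms are those of $L^p(\PP_N)$.

\begin{theorem}[Asymptotics of gap correlations]\label{thm:gaps}
Let $-1<s<1$. There exists $\delta(s)>0$ with the following property. For every $J>0$ and $m,q\geq1$, there exists $C>0$ such that, for all integers $N\geq2m$ and $1\leq d\leq N/2$, and all locally Lipschitz $F,G:(0,\infty)^m\to\R$ with gradients in $L^4$,
\begin{equation}\label{eq:main}
\bigl|\Cov[F_0,G_d]-\chi_N(F)\chi_N(G)K_N(d)\bigr|\leq C\,d^{s-2-\delta}\,[F]_d\,[G]_d.
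\end{equation}
Moreover, $|\chi_N(F)|\leq C\|(\nabla F)_0\|_4$. In particular,
\[
\Cov[y_0,y_d]=K_N(d)\bigl(1+O(d^{-\delta})\bigr).
\]
\end{theorem}

For $0<s<1$, Boursier \cite[Theorem~1]{Bou22} proved the bound $O(d^{s-2+\ve})$ for functions of single gaps. She also showed that each large dyadic range of distances, small compared with $N$, contains a distance where the covariance of the gaps is at most $-cd^{s-2}$. Theorem~\ref{thm:gaps} removes the loss $d^\ve$, gives the sign and the constant at every large distance, and covers $-1<s\leq0$. It also shows that an observable with zero susceptibility decorrelates strictly faster. The $L^4$ term in $[F]_d$ plays the role of the supremum norm in \cite{Bou22}, where the prefactor is stretched exponential rather than an arbitrary power.

The gap sequences are tight as $N\to\infty$. For $0<s<1$, they converge to the gaps of the Palm law of the process $\mathrm{Riesz}_{s,\beta}$ \cite[Theorems~3 and~4]{Bou22}. For $s=0$, the point process converges to $\mathrm{Sine}_\beta$ \cite{KS09,VV09}, so the limiting gaps are those of its Palm law.

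\begin{corollary}[Infinite volume]\label{cor:limit}
Let $-1<s<1$, and let $\PP_\infty$ be a limit of the laws of the gaps along a subsequence. For Lipschitz $F$ and $G$, the susceptibilities converge along this subsequence to limits $\chi(F)$ and $\chi(G)$, and
\[
\Cov_\infty[F_0,G_d]=-\kappa\,\chi(F)\chi(G)\,d^{s-2}+O(d^{s-2-\delta}).
\]
In particular, for every $\beta>0$, the spacings of $\mathrm{Sine}_\beta$ with unit intensity satisfy
\begin{equation}\label{eq:dyson}
\Cov[y_0,y_d]=-\frac{1}{\beta\pi^2d^2}+O(d^{-2-\delta}).
\end{equation}
\end{corollary}

Our second theorem concerns positions instead of labels. The pair correlation function $\rho_N$ is defined by $\E\sum_{i\neq j}f(z_i,z_j)=\iint f(x,x')\rho_N(x'-x)\dd x\dd x'$ for functions $f$ on $\T_N^2$.

\begin{theorem}[Asymptotics of the pair correlation]\label{thm:pair}
Let $0<s<1$ and $J>0$. There exist $\delta(s)>0$ and $C(s,J)>0$ such that, for every $N\geq2$ and every real $1\leq x\leq N/2$,
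\[
|\rho_N(x)-1-K_N(x)|\leq Cx^{s-2-\delta}.
\]
The pair correlation function of $\mathrm{Riesz}_{s,\beta}$ therefore satisfies, as $|x|\to\infty$,
\[
\rho(x)=1-\frac{(1-s)\cot(\pi s/2)}{4\pi\beta}\,\frac1{|x|^{2-s}}+O\bigl(|x|^{s-2-\delta}\bigr).
\]
\end{theorem}

Thus the leading term does not oscillate, however low the temperature. This fails for $s=0$, where an oscillating term dominates when $\beta>2$ \cite{Ass26}.

We do not optimize $\delta$, and we do not prove that the limit $\PP_\infty$ is unique for $s<0$. The method uses $\alpha<2$ and does not apply to $s\geq1$.

\subsection{Related results}
\subsubsection{Riesz gases}
The decay $|x|^{s-2}$ goes back to the analysis of the equilibrium equations by Alastuey and Martin \cite{AM85}; see the survey \cite{Lew22}. Beenakker \cite{Bee23} computed the smoothed pair correlation by a physical argument. The closest rigorous results are those of Boursier \cite{Bou21,Bou22}. Besides the bounds recalled above, she proved that the sum of $d$ gaps has variance $\sigma^2d^s(1+o(1))$ when $1\ll d\ll N$, where $s(1-s)\sigma^2=2\kappa$. The covariance of two gaps is half the second difference of this variance, so it is not determined by that asymptotic. For $-1<s<0$, Pei \cite{Pei26} bounded the displacements of the particles by combining the Brascamp--Lieb inequality with effective resistances. Lemma~\ref{lem:rigidity} uses the same combination.

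\subsubsection{Log-gases}
Formula \eqref{eq:dyson} is known as Dyson's conjecture, and appears for $\beta=2$ in Odlyzko's study of the zeros of the zeta function \cite{Odl87}. Riser, Tian and Kanzieper derived it for $\beta=2$, with correction terms, by Painlev\'e methods \cite{RTK23,TRK26}. The corresponding power spectra for $\beta=1,4$ are studied in \cite{FW24}. We know of no earlier proof for general $\beta$. The pair correlation of $\mathrm{Sine}_\beta$ is better understood. After the decay bounds of Qu and Valk\'o \cite{QV25} and of Dumaz and Malvy \cite{DM26}, Assiotis \cite{Ass26} found its leading asymptotics for every $\beta$. These works rely on diffusions specific to $s=0$.

\subsubsection{The Helffer--Sj\"ostrand equation}
This representation of covariances \cite{HS94} is a standard tool for gradient fields \cite{NS97,DD05}. Erd\H os and Yau \cite{EY15} applied its parabolic form to log-gases, and \cite{Bou22} uses its elliptic form in gap coordinates. We borrow three further ideas. The moment inequality of Lemma~\ref{lem:moment} is modelled on that of Nash \cite{Nas58}. The Fourier splitting argument is due to Schonbek \cite{Sch85}. The pairing of two solutions across a cutoff in Section~\ref{sec:cov} is a parabolic version of the duality argument that \cite[Section~4]{Bou22} uses for $s>1$.

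\subsection{Outline of the proofs}
Let $P_t$ be the Langevin semigroup. The covariance of $F$ and $G$ is the time integral of $2\E[\nabla P_tF\cdot\nabla P_tG]$. The vector $g_t=\nabla P_tF$ solves a heat equation whose jump rates are the entries of the Hessian. At time $t$, it spreads over a distance $R=t^{1/\alpha}$.

We test this equation against plane waves evaluated at the positions of the particles. Jumps longer than an intermediate scale $\ell$ see an almost uniform density, and produce the multiplier $\omega(k)$. Shorter jumps are truly random, but act as a second-order operator. Since $\alpha<2$, their relative effect is $(\ell/R)^{1-\alpha/2}$. The low Fourier modes of $g_t$ therefore follow the deterministic fractional heat equation, with a power-saving error. This saving absorbs all the losses $R^\ve$ that come from atypical gaps. Dissipation controls the high modes.

For a function of the gaps, $g_t$ has zero sum, and its shape is determined by its dipole moment. We show that this moment concentrates, by applying the decay estimate to the moment itself. The homogeneity of $V$ then identifies its mean with $\chi_N(F)$.

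For a function of the positions, the sum of $g_t$ does not vanish. An integration by parts shows that $\rho_N$ is smooth on the scale $x^{s/2}$ at distance $x$. We may thus replace the density by a band-limited linear statistic. For this statistic, Bernstein's inequality and a Poincar\'e inequality show that the sum of $g_t$ is negligible.

\subsection{Organization of the paper}
\begin{itemize}
\item Section~\ref{sec:prelim} proves rigidity estimates and compares sums over particles with integrals.
\item Section~\ref{sec:HS} sets up the parabolic Helffer--Sj\"ostrand equation.
\item Section~\ref{sec:decay} proves the decay of its solution and follows the low modes.
\item Section~\ref{sec:cov} deduces the asymptotics of a covariance from those of the low modes.
\item Section~\ref{sec:gaps} proves Theorem~\ref{thm:gaps} and Corollary~\ref{cor:limit}.
\item Section~\ref{sec:pair} proves Theorem~\ref{thm:pair}.
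\end{itemize}

\subsection{Notation}
\begin{itemize}
\item \emph{Labels and distances.} Sums over labels run over $\Z/N\Z$, and $\sum_{i<j}$ runs over unordered pairs. The cyclic distance of labels is $d_N$. For $x\in\T_N$, let $|x|_N$ be its distance to $0$, and let $\br x=(1+(N/\pi)^2\sin^2(\pi x/N))^{1/2}$. This function is smooth, $1$-Lipschitz, increasing in $|x|_N$ and comparable to $1+|x|_N$. Frequencies $k$ in sums lie in $(2\pi/N)\Z$.
\item \emph{Cutoffs.} The function $\zeta:\R\to[0,1]$ is smooth and even, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. The Schwartz function $\phi$ has Fourier transform $\hat\phi(k)=\zeta(2k)$. We let
\[
\phi_\ell(x)=\sum_{l\in\Z}\frac1\ell\,\phi\Bigl(\frac{x+lN}\ell\Bigr)=\frac1N\sum_k\hat\phi(\ell k)e^{\ii kx}.
\]
\item \emph{Constants.} We use a small parameter $\ve$, which is chosen last, and a reference scale $n\geq n_0$, with $n_0$ a large constant. The constants $C,c>0$ may depend on all fixed parameters, but not on $N$, $n$, $d$ or the observables. In exponents of length scales, they depend only on $s$ and on the weight exponent $\gamma$ of Section~\ref{sec:decay}. As in \cite{Bou22}, $C_n$ stands for a quantity $Cn^{C\ve}$.
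\end{itemize}

\section{Preliminaries}\label{sec:prelim}
This section contains the estimates that do not involve the dynamics.

\subsection{The Hessian and a regularization}
The Hessian of $H$ is the bilinear form
\[
a(v,w)=\sum_{i<j}a_{ij}(v_i-v_j)(w_i-w_j),\qquad a_{ij}=V''(z_i-z_j)>0.
\]
Hence the law of the gaps is log-concave.

For $s\leq0$, the repulsion may be too weak to prevent collisions. In this case, we replace $V$ by $V+\varsigma V^\sharp$, where $V^\sharp$ is the potential \eqref{eq:V} with $s=1/2$ and $J=1$. Let $W=\varsigma\sum_{i<j}|z_i-z_j|_N^{-1/2}$. Note that $V^\sharp(x)-\frac43|x|_N^{-1/2}$ is bounded for fixed $N$. As $\varsigma\to0$ with $N$ fixed, the density of the new law with respect to the old one therefore tends to $1$ boundedly, and $\E e^W\to1$. All terms in Theorem~\ref{thm:gaps} then converge. So it suffices to prove that theorem for $0<\varsigma\leq N^{-1/2}$ so small that $\E e^W\leq1+N^{-2}$, with constants independent of $\varsigma$. From now on, $V$, $H$ and $a$ are the regularized objects, while $\omega$ and $K_N$ are unchanged. For $s>0$, we set $\varsigma=W=0$.

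Since $V'(N/2)=0$, we have
\begin{equation}\label{eq:Vbounds}
V''(x)\geq J|x|_N^{-1-\alpha},\qquad |V^{(l)}(x)|\leq C_l|x|_N^{-s-l}\quad(l\geq1).
\end{equation}
The upper bounds hold for $|x|_N\geq1$, and for all $x\neq0$ if $s>0$. Unfolding the circle gives
\begin{equation}\label{eq:symbol}
\int_{\T_N}V''(x)(1-\cos kx)\dd x=\omega(k)+O(k^2)\qquad(k\in(2\pi/N)\Z),
\end{equation}
where the error $C\varsigma|k|^{3/2}$ comes from the regularization.

\subsection{Rigidity}
An \emph{anchor} $o$ is either a given particle, which we label $z_0$, or a fixed point of $\T_N$. In the second case, statements about labels refer to the labelling with $z_0\leq o<z_1$, under which the law of the gaps is tilted by the factor $y_0$. Let $\xi_i=z_i-o\in\T_N$. For $g\in\R^N$, define
\[
|g|_\sigma^2=\sum_i\br{\xi_i}^{2\sigma}g_i^2,\qquad S_\sigma(g)=\sum_i\br{\xi_i}^\sigma|g_i|,\qquad \hat g(k)=\sum_ie_ig_i,\quad e_i=e^{-\ii k\xi_i}.
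\]
The effective resistance between the labels $0$ and $j$ is $\mc R_j=\sup\{(v_j-v_0)^2:a(v,v)\leq1\}$.

\begin{lemma}[Rigidity]\label{lem:rigidity}
Let $o$ be an anchor and $\ve>0$. There is a random variable $\Lambda\geq1$, with $\|\Lambda\|_p\leq C(p,\ve)$ for every $p<\infty$, such that the following hold with $\Lambda_i=\Lambda\br{\xi_i}^\ve$.
\begin{enumerate}
\item For $i\in\Z$, we have $|z_i-z_0-i|\leq\Lambda|i|^{\alpha/2}$. If $|i|\leq N/2$, then $|i|\leq\Lambda\br{\xi_i}$ and $\mc R_i\leq\Lambda\br{\xi_i}^{\max(s,0)+\ve}$.
\item For $L\geq1$, at most $\Lambda L$ particles satisfy $\br{\xi_i}\leq L$.
\item For $f\in C^1(\T_N)$,
\begin{equation}\label{eq:quadrature}
\Bigl|\sum_jf(z_j-z_i)-\int_{\T_N}f\Bigr|\leq\Lambda_i\int_{\T_N}|f'(x)|\br x^{\alpha/2}\dd x.
\end{equation}
The same holds with $o$ and $\Lambda$ in place of $z_i$ and $\Lambda_i$.
\item For $\ell\geq1$,
\begin{equation}\label{eq:energy}
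\sum_{j\neq i}a_{ij}\min(|z_i-z_j|_N,\ell)^2\leq\Lambda_i\ell^{2-\alpha}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, the tilt by $y_0$ does not affect the finiteness of moments. We therefore work with the untilted law.

\step1{resistances}
A log-concave real random variable $Y$ satisfies $\|Y\|_p\leq C_p\|Y\|_1$ \cite{Bor74}. Since $\E y_i=1$, the gaps have bounded moments. Let $I,I'$ be two sets of at least $2^l$ labels, inside a block of at most $2^{l+1}$ consecutive labels that spans an arc of length $L$. By Jensen's inequality and \eqref{eq:Vbounds}, the averages of $v$ over $I$ and $I'$ satisfy
\[
(\bar v_I-\bar v_{I'})^2\leq\frac1{|I||I'|}\sum_{i\in I,\,i'\in I'}(v_i-v_{i'})^2\leq C4^{-l}L^{2+s}a(v,v).
\]
Here $\|L\|_p\leq C_p2^l$. For $1\leq j\leq N/2$, we join $\{0\}$ to $\{j\}$ through the blocks $[0,2^l)$ and $(j-2^l,j]$ with $2^l\leq j$. This gives
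\[
\|\mc R_j^{1/2}\|_p\leq C_p\sum_{2^l\leq j}2^{ls/2}\leq C_pj^{\max(s,0)/2}\log(2j).
\]
The Brascamp--Lieb inequality \cite{BL76} states that a function $f$ of the gaps satisfies
\begin{equation}\label{eq:BL}
\Var f\leq\E\sup\{(\nabla f\cdot v)^2:a(v,v)\leq1\}.
\end{equation}
Hence $\Var[z_j-z_0]\leq\E\mc R_j$. By log-concavity, $\|z_j-z_0-j\|_p$ obeys the same bound as $\|\mc R_j^{1/2}\|_p$.

\step2{counting}
The difference $z_{i+j}-z_i-j$ is $N$-periodic in $j$, and $\max(s,0)<\alpha$. Summing high moments shows that
\[
\Lambda^0=1+\sup_{i\in\Z,\,j\neq0}\frac{|z_{i+j}-z_i-j|}{(1+|i|)^\ve|j|^{\alpha/2}}
\]
has bounded moments. So does $\sup_{|j|\leq N/2}\mc R_j(1+|j|)^{-\max(s,0)-\ve}$. Since $\alpha<2$, we also have $|j|\leq2|z_j-z_0|+C(\Lambda^0)^C$ for every $j\in\Z$. This proves (1).

Let $\nu$ be the number of points of the lifted configuration in $(z_i,z_i+x]$, and let $L=\Lambda^0(1+|i|)^\ve$. Then $|\nu-x|\leq1+L(\nu+1)^{\alpha/2}$, and hence $|\nu-x|\leq CL^C(1+x)^{\alpha/2}$. The same holds to the left of $z_i$, and around $o$ with $i=0$. After decreasing $\ve$, this gives (2), and an integration by parts gives (3).

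In (4), the particles at distance at least $1$ from $z_i$ are summed over dyadic shells, using the same count and \eqref{eq:Vbounds}. Each of the other particles contributes at most $C(1+W)$ if $s\leq0$, and at most $C(y_{i-1}^{-s}+y_i^{-s})$ if $s>0$. In the latter case, $\|1/y_i\|_p\leq C_p$ for every $p$ by \cite[Lemma~2.1]{Bou22}, so $\sup_iy_i^{-1}(1+|i|)^{-\ve}$ has bounded moments. This proves (4).
\end{proof}

We record two consequences. By (2), the sum of $\br{\xi_i}^{-\nu}$ is at most $C\Lambda L^{1-\nu}$, over $\br{\xi_i}\leq L$ if $\nu<1$ and over $\br{\xi_i}\geq L$ if $\nu>1$. In particular,
\begin{equation}\label{eq:l1}
S_\sigma(g)\leq C\Lambda|g|_{\sigma+1/2+\ve}.
\end{equation}
Next, let $U$ be a random variable whose $L^p$ norm, for some fixed $p>2$, is at most a fixed power of $n$. Splitting according to whether $\Lambda^C\leq n^\ve$, and using H\"older's inequality on the complement, gives
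\begin{equation}\label{eq:trunc}
\|\Lambda^CU\|_2\leq n^\ve\|U\|_2+Cn^{-20}.
\end{equation}

\subsection{Fourier analysis on the particles}
The next lemma replaces Plancherel's identity.

\begin{lemma}\label{lem:plancherel}
For $\ell\geq1$ and $g,h\in\R^N$,
\[
\Bigl|g\cdot h-\frac1N\sum_k\hat\phi(\ell k)\hat g(k)\overline{\hat h(k)}\Bigr|\leq C\ell^\alpha a(g,g)^{1/2}a(h,h)^{1/2}+C\ell^{\alpha/2-1}\Lambda|g|_\ve|h|_0.
\]
\end{lemma}

\begin{proof}
With $\mu_i=\sum_j\phi_\ell(z_j-z_i)$, the sum over $k$ equals
\[
\sum_{i,j}\phi_\ell(z_j-z_i)g_ih_j=\sum_i\mu_ig_ih_i-\sum_{i<j}\phi_\ell(z_j-z_i)(g_i-g_j)(h_i-h_j).
\]
By \eqref{eq:quadrature}, $|\mu_i-1|\leq C\Lambda_i\ell^{\alpha/2-1}$. Since $|\phi(x)|\leq C|x|^{-1-\alpha}$, we have $|\phi_\ell|\leq C\ell^\alpha V''$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

For $1\leq\ell\leq N/4$, we split $a=a^<+a^>$ by multiplying $a_{ij}$ by $\zeta(|z_i-z_j|_N/\ell)$ and by its complement to $1$. Plane waves almost diagonalize the second part.

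\begin{lemma}\label{lem:long}
For $k\in(2\pi/N)\Z$ and $g\in\R^N$,
\[
|a^>(g,e)-\omega(k)\hat g(k)|\leq Ck^2\ell^{2-\alpha}|\hat g(k)|+C|k|\ell^{-\alpha/2}\Lambda S_\ve(g).
\]
\end{lemma}

\begin{proof}
We have $a^>(g,e)=\sum_ig_ie_i\sum_jf(z_j-z_i)$, where $f(x)=V''(x)(1-\zeta(|x|_N/\ell))(1-e^{-\ii kx})$. By \eqref{eq:symbol}, the integral of $f$ is $\omega(k)+O(k^2\ell^{2-\alpha})$. The derivative $f'$ vanishes for $|x|_N\leq\ell$ and is $O(|k||x|_N^{-1-\alpha})$. It remains to apply \eqref{eq:quadrature}.
\end{proof}

Finally, we compute the harmonic kernel.

\begin{lemma}\label{lem:kernel}
For $t>0$ and $0<d\leq N/2$,
\[
\frac1N\sum_{k\neq0}\frac{k^2}{\omega(k)}e^{-2t\omega(k)}e^{\ii kd}=K_N(d)+O(td^{-3}).
\]
\end{lemma}

\begin{proof}
For $0<\sigma<2$, the inverse Fourier transform of $|k|^\sigma$ on $\R$ equals $-\pi^{-1}\Gamma(1+\sigma)\sin(\pi\sigma/2)|x|^{-1-\sigma}$ away from $0$. With $\sigma=1-s$ and the reflection formula, that of $k^2/\omega(k)$ equals $-\kappa|x|^{s-2}$. The $l$-th derivative of $k^2(e^{-2t\omega(k)}-1)/\omega(k)$ is $O(t|k|^{2-l})$. Integrating by parts on dyadic frequency shells, its inverse transform is $O(t|x|^{-3})$ away from $0$. The Poisson summation formula gives the result.
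\end{proof}

\section{The parabolic Helffer--Sj\"ostrand equation}\label{sec:HS}
Let $\mc L=-\Delta+\nabla H\cdot\nabla$ be the generator of the Dirichlet form $\E|\nabla f|^2$, whose domain is $H^1=H^1(\PP_N)$. Let $P_t=e^{-t\mc L}$. For vector fields with entries in $H^1$, let
\[
\mc Q(g,v)=\E\Bigl[\sum_i\nabla g_i\cdot\nabla v_i+a(g,v)\Bigr].
\]

\begin{lemma}\label{lem:HS}
Let $F\in H^1$ and $g_t=\nabla P_tF$. Then $g_t$ is continuous in $L^2$ for $t\geq0$ and smooth in $t>0$ with values in $H^1$. For every field $v$ with entries in $H^1$,
\begin{equation}\label{eq:HS}
\E[\partial_tg_t\cdot v]+\mc Q(g_t,v)=0.
\end{equation}
\end{lemma}

\begin{proof}
In this proof, constants depend on $N$ and $\varsigma$. Let $s'=s$ if $s>0$, let $s'=1/2$ otherwise, and let $y_*$ be the smallest gap. The energy is the sum of $c\sum_iy_i^{-s'}$ and of a convex function of the gaps. Differentiating in the direction $(y_i-1)_i$ gives $|\nabla H|\geq cy_*^{-1-s'}-C$, while $\Delta H\leq Cy_*^{-2-s'}$. Hence $\lambda|\nabla H|^2-\Delta H\geq\operatorname{dist}(\cdot,\partial\Omega)^{-2}-C(\lambda)$ for every $\lambda>0$.

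This is the collision condition of \cite[Lemma~A.1]{Bou22}. It implies that $C_c^\infty(\Omega)$ is a core for $\mc L$ and is dense in $H^1$; see \cite[Appendix~A]{Bou21} and \cite[Appendix~A]{Bou22}. By integration by parts, it also gives $\E[f^2\Delta H]\leq C\|f\|_{H^1}^2$, so $\mc Q$ is continuous on $H^1$. For $f$ and $v$ in $C_c^\infty$, we have
\[
\mc Q(\nabla f,\nabla f)=\|\mc Lf\|_2^2,\qquad \mc Q(\nabla f,v)=\E[\mc Lf\,(\nabla H\cdot v-\operatorname{div}v)].
\]
Both identities extend to $f$ in the domain of $\mc L$. For $f=P_tF$, the last expectation equals $\E[\nabla\mc Lf\cdot v]$. This gives \eqref{eq:HS} by density, and the spectral theorem gives the regularity in $t$.
\end{proof}

Since $H$ is convex, the Bakry--\'Emery gradient bounds hold \cite{BGL14,AGS14}:
\begin{equation}\label{eq:BE}
|\nabla P_tF|\leq P_t|\nabla F|,\qquad 2t|\nabla P_tF|^2\leq P_t(F^2).
\end{equation}
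Differentiating $\Cov[P_tF,P_tG]$ gives
\begin{equation}\label{eq:cov}
\Cov[F,G]=2\int_0^T\E[\nabla P_tF\cdot\nabla P_tG]\dd t+\Cov[P_TF,P_TG].
\end{equation}
We call $X_t=\sum_i\partial_iP_tF=\hat g_t(0)$ the \emph{mass} of the solution. Rotations commute with $P_t$, so $X_t=P_tX_0$. The mass vanishes when $F$ is a function of the gaps.

Given an anchor, we measure the solution by $M_\sigma(t)=\||g_t|_\sigma\|_2$ and $\mc D_\sigma(t)=\E\sD_\sigma(g_t)$, where
\[
\sD_\sigma(g)=\sum_i\br{\xi_i}^{2\sigma}|\nabla g_i|^2+\sum_{i<j}a_{ij}\min(\br{\xi_i},\br{\xi_j})^{2\sigma}(g_i-g_j)^2.
\]
Taking $v=g_t$ in \eqref{eq:HS} gives $(M_0^2)'=-2\mc D_0$. For both kinds of anchors, $|\nabla\xi_i|\leq2$.

\section{Decay of the solution}\label{sec:decay}
Fix a weight exponent $\gamma$ that is \emph{admissible}, in the sense that
\[
\max(3/2,\alpha)<\gamma<\alpha+1/2\quad\text{if }\alpha>1,\qquad 3/2<\gamma<\alpha+3/2\quad\text{if }\alpha\leq1.
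\]
When $\alpha\leq1$, we only consider observables with zero mass. For $1\leq R_0\leq n$, we say that $F$ is \emph{localized at scale $R_0$} if
\[
M_0(0)\leq R_0^{-3/2},\qquad M_\gamma(0)\leq R_0^{\gamma-3/2},\qquad \|\nabla F\|_4\leq n^q,
\]
where $q$ is a fixed exponent, whose value may increase from one use to the next. These are the sizes of a dipole of width $R_0$. We set
\[
R_t=(R_0^\alpha+t)^{1/\alpha},\qquad \delta_0=(1-\alpha/2)^2.
\]

\begin{proposition}\label{prop:decay}
Let $F$ be localized at scale $R_0$, let $R_T\leq Cn^2$, and let
\[
b=\sup_{t\leq T}R_t(1+R_t/N)\|X_t\|_2,\qquad A=1+b.
\]
Then, for $t\leq T$, for $0\leq\sigma<\gamma$ and $0\leq\sigma'<\gamma-1/2$, and for $\ve$ small enough,
\begin{gather}
M_\gamma(t)^2+\int_0^t\mc D_\gamma\leq C_nA^2R_t^{2\gamma-3},\label{eq:dec1}\\
\|\Lambda^C|g_t|_\sigma\|_2\leq C_nAR_t^{\sigma-3/2},\qquad \|\Lambda^CS_{\sigma'}(g_t)\|_2\leq C_nAR_t^{\sigma'-1}.\label{eq:dec2}
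\end{gather}
Moreover, for $k\in(2\pi/N)\Z$ with $|k|\leq R_t^{\delta_0-1}$,
\begin{equation}\label{eq:dec3}
\bigl\|\hat g_t(k)-e^{-t\omega(k)}P_t\hat g_0(k)\bigr\|_2\leq C_nA\bigl(|k|R_0^{-\delta_0}+n^{-20}\bigr).
\end{equation}
\end{proposition}

\subsection{A moment inequality}
The first step controls the weighted norm by the unweighted one.

\begin{lemma}\label{lem:moment}
Let $\theta=(\alpha-\ve)/\gamma\in(0,1)$ and $\mathsf m(t)=\|\Lambda^{1/\theta}|g_t|_0\|_2$. Then
\begin{equation}\label{eq:moment}
(M_\gamma^2)'+c\mc D_\gamma\leq CM_\gamma^{2-\theta}\mathsf m^\theta.
\end{equation}
In particular, $M_\gamma(t)^\theta\leq M_\gamma(0)^\theta+C\int_0^t\mathsf m^\theta$.
\end{lemma}

\begin{proof}
Let $w_i=\br{\xi_i}^\gamma$ and $\sigma=\gamma-\alpha+\ve=(1-\theta)\gamma$. We test \eqref{eq:HS} with $v_i=w_i^2g_i$. By H\"older's inequality, $\|\Lambda|g|_\sigma\|_2\leq M_\gamma^{1-\theta}\mathsf m^\theta$. It therefore suffices to show that, pointwise,
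\[
\sum_i\nabla g_i\cdot\nabla v_i+a(g,v)\geq c\,\sD_\gamma(g)-C\Lambda|g|_\gamma|g|_\sigma.
\]
The first sum is at least $\frac12\sum_iw_i^2|\nabla g_i|^2-C|g|_{\gamma-1}^2$, and $|g|_{\gamma-1}^2\leq|g|_\gamma|g|_\sigma$. We split $a(g,v)$ into two sets of pairs.

\step1{comparable pairs}
Suppose that $1/4\leq\br{\xi_i}/\br{\xi_j}\leq4$. We have
\begin{align*}
(g_i-g_j)(v_i-v_j)&=(w_ig_i-w_jg_j)^2-(w_i-w_j)^2g_ig_j\\
&\geq\tfrac12\min(w_i,w_j)^2(g_i-g_j)^2-2(w_i-w_j)^2(g_i^2+g_j^2).
\end{align*}
Also $|w_i-w_j|\leq C\br{\xi_i}^{\gamma-1}\min(|z_i-z_j|_N,\br{\xi_i})$. By \eqref{eq:energy} with $\ell=\br{\xi_i}$, the negative terms contribute at most $C\Lambda\sum_i\br{\xi_i}^{2\gamma-\alpha+\ve}g_i^2\leq C\Lambda|g|_\gamma|g|_\sigma$.

\step2{separated pairs}
Suppose that $\br{\xi_j}<\br{\xi_i}/4$, so that $|z_i-z_j|_N\geq\frac34\br{\xi_i}$. Then
\[
(g_i-g_j)(v_i-v_j)\geq\tfrac12w_j^2(g_i-g_j)^2-w_i^2g_ig_j.
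\]
Let $B_i=\sum_ja_{ij}g_j$, the sum being over these $j$. The last terms contribute at most $|g|_\gamma|B|_\gamma$. We claim that
\[
|B_i|\leq C\Lambda^{1/2}\br{\xi_i}^{-1/2-\alpha-\sigma}|g|_\sigma.
\]
If $\alpha>1$, then $\sigma<1/2$, and the claim follows from $a_{ij}\leq C\br{\xi_i}^{-1-\alpha}$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:rigidity}(2). If $\alpha\leq1$, then $1/2<\sigma<3/2$, and the zero mass gives
\[
B_i=\sum_{\br{\xi_j}<\br{\xi_i}/4}\bigl(V''(\xi_i-\xi_j)-V''(\xi_i)\bigr)g_j-V''(\xi_i)\sum_{\br{\xi_j}\geq\br{\xi_i}/4}g_j.
\]
The difference in the first sum is $O(\br{\xi_j}\br{\xi_i}^{-2-\alpha})$, and the same argument bounds both sums.

Since $\alpha+\sigma=\gamma+\ve$, the claim gives $|B|_\gamma\leq C\Lambda|g|_\sigma$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:decay}}
In this proof, we redefine $A=1+\sup_{t\leq T}R_t^{3/2}M_0(t)$, which is finite. Steps~1 and~2 prove the three estimates with this $A$, and Step~3 shows that $A\leq C_n(1+b)$. We write $R=R_t$, and note that $R^\ve\leq C_n$.

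\step1{weighted bounds}
By \eqref{eq:BE}, $\|g_t\|_4\leq n^q$. Hence \eqref{eq:trunc} gives $\|\Lambda^C|g_t|_0\|_2\leq C_nAR^{-3/2}$. We insert this in Lemma~\ref{lem:moment}. Since $\gamma>3/2$,
\[
\int_0^tR_u^{-3\theta/2}\dd u\leq CR^{\alpha-3\theta/2}=CR^{\theta(\gamma-3/2)+\ve}.
\]
This bounds $M_\gamma$, and integrating \eqref{eq:moment} gives \eqref{eq:dec1}. Interpolation between $|g|_0$ and $|g|_\gamma$, together with \eqref{eq:l1}, gives \eqref{eq:dec2}. At $t=0$, these bounds hold without the factor $A$.

Let $\sD=\sD_0+R^{-2\gamma}\sD_\gamma$. Consider a \emph{dyadic interval} $I$, that is, a time interval on which $R_t$ varies by a factor at most $2$. Its length is at most $CR^\alpha$. By \eqref{eq:dec1} and $(M_0^2)'=-2\mc D_0$,
\begin{equation}\label{eq:dyadic}
\int_I\E\sD\leq C_nA^2R^{-3},\qquad\text{hence}\qquad\int_I(\E\sD)^{1/2}\leq C_nAR^{(\alpha-3)/2}.
\end{equation}
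The Cauchy--Schwarz inequality with the weights $(1+\br{\xi_i}/R)^2$ also gives
\begin{equation}\label{eq:gradl1}
\sum_i|\nabla g_i|\leq C(\Lambda R\,\sD)^{1/2}.
\end{equation}

\step2{the low modes}
The case $k=0$ of \eqref{eq:dec3} is the identity $X_t=P_tX_0$. Let $k\neq0$. The condition $|k|\leq R_t^{\delta_0-1}$ then holds at all earlier times. For a complex $Z\in H^1$, we test \eqref{eq:HS} with $v_i=e_i\bar Z$. Writing $\hat g=\hat g_t(k)$, we obtain
\begin{equation}\label{eq:mode}
\E\bigl[\partial_t\hat g\,\bar Z+\nabla\hat g\cdot\nabla\bar Z+\omega(k)\hat g\bar Z\bigr]=\E\bigl[\mathsf f\cdot\nabla\bar Z+\mathsf r\bar Z\bigr],
\end{equation}
where
\[
\mathsf f=\sum_ig_i\nabla e_i,\qquad \mathsf r=\omega(k)\hat g-a(g,e)-\sum_i\nabla g_i\cdot\nabla e_i.
\]
Since $|\mathsf f|\leq2|k|S_0(g)$ and $\alpha<2$, \eqref{eq:dec2} gives $\int_0^t\|\mathsf f\|_2^2\leq C_nA^2k^2R_0^{\alpha-2}$.

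To bound $\mathsf r$, we split $a$ at the scale $\ell=R^{\alpha/2}$. Then $\ell^{2-\alpha/2}=R^{1-\delta_0}\leq1/|k|$. In particular, $\ell\leq N/4$ and $k^2\ell^{2-\alpha}\leq|k|\ell^{-\alpha/2}$. For the short pairs, we use $|e_i-e_j|\leq|k||z_i-z_j|_N$ and the Cauchy--Schwarz inequality with the weights $(1+\min(\br{\xi_i},\br{\xi_j})/R)^2$. By \eqref{eq:energy},
\[
|a^<(g,e)|\leq C|k|\sD^{1/2}\Bigl(\sum_i\frac{\Lambda_i\ell^{2-\alpha}}{(1+\br{\xi_i}/R)^2}\Bigr)^{1/2}\leq C_n\Lambda|k|R^{1/2}\ell^{1-\alpha/2}\sD^{1/2}.
\]
With Lemma~\ref{lem:long} and \eqref{eq:gradl1}, this gives
\[
|\mathsf r|\leq C_n\Lambda|k|\bigl(R^{1/2}\ell^{1-\alpha/2}\sD^{1/2}+\ell^{-\alpha/2}S_\ve(g)\bigr).
\]
By \eqref{eq:dyadic} and \eqref{eq:dec2}, the integral of $\|\mathsf r/\Lambda\|_2$ over a dyadic interval is at most
\[
C_nA|k|\bigl((\ell/R)^{1-\alpha/2}+R^{\alpha-1}\ell^{-\alpha/2}\bigr)=2C_nA|k|R^{-\delta_0}.
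\]
Summing over the dyadic intervals gives $\int_0^t\|\mathsf r/\Lambda\|_2\leq C_nA|k|R_0^{-\delta_0}$.

Now let $Z_t=\hat g_t(k)-e^{-t\omega(k)}P_t\hat g_0(k)$. It satisfies \eqref{eq:mode} in place of $\hat g$, and $Z_0=0$. Testing this equation with $Z_t$ gives
\[
\frac{\mathrm d}{\mathrm dt}\|Z_t\|_2^2\leq\|\mathsf f\|_2^2+2\|\mathsf r/\Lambda\|_2\|\Lambda Z_t\|_2.
\]
We have $|\hat g|\leq C\Lambda|g|_\gamma^{1/\gamma}|g|_0^{1-1/\gamma}$, with $|g|_\gamma\in L^2$ and $|g|_0\in L^4$. Hence $Z_t/A$ is bounded in some $L^p$ with $p>2$ by a power of $n$, and \eqref{eq:trunc} gives $\|\Lambda Z_t\|_2\leq C_n(\|Z_t\|_2+An^{-20})$. Integrating in time and absorbing $\sup_{u\leq t}\|Z_u\|_2$ proves \eqref{eq:dec3}.

\step3{Fourier splitting}
Assume first that $R_0\geq n^{C_0\ve}$, with a large $C_0$ depending on $s$ and $\gamma$. We apply Lemma~\ref{lem:plancherel} with $h=g$ and $\ell=\lambda R$, where $\lambda$ is a small constant. Only the frequencies $|k|\leq1/\ell$ appear, and \eqref{eq:dec3} applies to them. Since $\|\hat g_0(k)-X_0\|_2\leq C|k|\|S_1(g_0)\|_2\leq C_n|k|$, we get
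\[
\|\hat g_t(k)\|_2\leq\|X_t\|_2+C_n(1+AR_0^{-\delta_0})/R.
\]
There are at most $N/\ell$ nonzero such frequencies, and the zero frequency contributes $\|X_t\|_2^2/N$. Therefore
\[
M_0^2\leq C\lambda^\alpha R^\alpha\mc D_0+B^2R^{-3},\qquad B=C_n\bigl(1+b+AR_0^{-\delta_0/2}\bigr),
\]
where the first constant $C$ does not depend on $\lambda$. The function $U=R^3M_0^2$ then satisfies
\[
U'=\frac3\alpha R^{-\alpha}U-2R^3\mc D_0\leq R^{-\alpha}\Bigl(\frac3\alpha U-\frac2{C\lambda^\alpha}(U-B^2)\Bigr).
\]
We fix $\lambda$ with $C\lambda^\alpha\leq\alpha/3$. Then $U'\leq0$ whenever $U\geq2B^2$. Since $U(0)\leq1$, it follows that $A\leq C_n(1+b+AR_0^{-\delta_0/2})$. For $C_0$ large, the last term is absorbed.

If $R_0<n^{C_0\ve}$, then $F/C_n$ is localized at scale $n^{C_0\ve}$. Changing the scale multiplies $R_t$ and $b$ by at most $C_n$. So $A\leq C_n(1+b)$ in this case too.\qed

\section{Asymptotics of a covariance}\label{sec:cov}
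We now pair two solutions. In this section, $n=d\leq N/2$. The observables $F$ and $G$ have anchors $o_F$ and $o_G$ such that $\|o_G-o_F-d\|_p\leq C_pd^{\alpha/2}$ for every $p$. We write $g_t=\nabla P_tF$ and $h_t=\nabla P_tG$, and measure each solution from its own anchor. For $\eta>0$, let
\[
T_1=d^{\alpha(1-\eta)},\qquad T=d^{\alpha(1+\eta)},\qquad \ell=d^{1-4\eta/\alpha}.
\]

\begin{proposition}\label{prop:cov}
Let $c_0>0$, let $\eta$ be small in terms of $s$ and $c_0$, and let $\ve$ be small in terms of $\eta$. Assume that $F$ satisfies the following conditions, and that $G$ satisfies the same conditions with a number $\chi_G$.
\begin{enumerate}
\item[(H1)] The function $F/C_n$ is localized at a scale $R_0\leq d^{1/2}$. The entries of $g_0$ with $|\xi_i|_N\geq d/16$ form a vector of $L^2$ norm at most $d^{-10}$.
\item[(H2)] The quantity $b$ of Proposition~\ref{prop:decay} is at most $1$.
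\item[(H3)] $\Var[P_TF]\leq C_nT^{1-3/\alpha}$.
\item[(H4)] There is a real number $\chi_F$ with $|\chi_F|\leq C_n$ such that, for $T_1\leq t\leq T$ and $|k|\leq1/\ell$,
\[
\bigl\|\hat g_t(k)+\ii k\chi_Fe^{-t\omega(k)}\bigr\|_2\leq C_nd^{-1-c_0}.
\]
\end{enumerate}
Then $\Cov[F,G]=\chi_F\chi_GK_N(d)+O(d^{s-2-c\eta})$, with $c=c(s)>0$.
\end{proposition}

\begin{proof}
We use \eqref{eq:cov}, and recall that $s-2=\alpha-3$. By (H3), its last term is at most $C_nd^{(\alpha-3)(1+\eta)}$. We enlarge $\Lambda$ so that it serves for both anchors and is at least $d$ on the event $|o_G-o_F|_N<d/2$. This event has probability $O(d^{-p})$ for every $p$, so the moments of $\Lambda$ stay bounded.

\step1{times larger than $T_1$}
We apply Lemma~\ref{lem:plancherel} to $g_t\cdot h_t$. After integration over $[T_1,T]$, its two errors are at most
\[
C_n\ell^\alpha d^{-3(1-\eta)}=C_nd^{\alpha-3-\eta}\qquad\text{and}\qquad C_n\ell^{\alpha/2-1}d^{(\alpha-3)(1-\eta)}.
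\]
Because the anchors differ, the main term is
\[
\frac1N\sum_k\hat\phi(\ell k)\,\E\bigl[e^{\ii k(o_G-o_F)}\hat g_t(k)\overline{\hat h_t(k)}\bigr].
\]
We insert (H4), and then replace $o_G-o_F$ by $d$. After integration in time, this costs at most
\[
C_nT\ell^{-1}\bigl(\ell^{-1}d^{-1-c_0}+\ell^{-3}d^{\alpha/2}\bigr)\leq C_nd^{\alpha-3+C\eta}\bigl(d^{-c_0}+d^{\alpha/2-1}\bigr).
\]
Up to acceptable errors, $2\int_{T_1}^T\E[g_t\cdot h_t]\dd t$ therefore equals
\[
\frac{\chi_F\chi_G}N\sum_{k\neq0}\hat\phi(\ell k)\frac{k^2}{\omega(k)}\bigl(e^{-2T_1\omega(k)}-e^{-2T\omega(k)}\bigr)e^{\ii kd}.
\]
The factor $\hat\phi(\ell k)$ can be removed, since $T_1\omega(k)\geq cd^\eta$ where it differs from $1$. The terms with $T$ contribute $O(C_nT^{1-3/\alpha})$. By Lemma~\ref{lem:kernel}, the terms with $T_1$ contribute $\chi_F\chi_GK_N(d)+O(C_nd^{\alpha-3-\alpha\eta})$.

\step2{a commutator for short times}
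By self-adjointness, $2\int_0^{T_1}\E[g_t\cdot h_t]\dd t=\int_0^{2T_1}\E[g_t\cdot h_0]\dd t$. Let $\vartheta(x)=\zeta(16|x-o_G|_N/d)$ and $\vartheta_i=\vartheta(z_i)$. For $0\leq u\leq t$, consider $\E[\vartheta g_u\cdot h_{t-u}]$, where $\vartheta$ multiplies entrywise. By (H1), this quantity is $O(C_nd^{-10})$ at $u=0$, and it is $\E[g_t\cdot h_0]+O(C_nd^{-10})$ at $u=t$. By \eqref{eq:HS}, its derivative in $u$ is $\E\,\mc C(g_u,h_{t-u})$, where
\[
\mc C(g,h)=\sum_i\nabla\vartheta_i\cdot(g_i\nabla h_i-h_i\nabla g_i)-\sum_{i\neq j}a_{ij}(\vartheta_i-\vartheta_j)g_ih_j.
\]
It remains to bound the integral of $\E|\mc C(g_u,h_{u'})|$ over $(u,u')\in[0,2T_1]^2$. We split $a=a^<+a^>$ at the scale $d/64$.

\step3{the local part}
The first sum in $\mc C$ and the pairs in $a^<$ only involve particles whose distance to $o_G$ lies between $d/32$ and $d/4$. Their weights $\br{\xi_i}$ with respect to both anchors are at least $d/(C\Lambda)$. We group $(i,j)$ with $(j,i)$, and write
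\[
g_ih_j-g_jh_i=(g_i-g_j)h_i-g_i(h_i-h_j).
\]
For these particles, \eqref{eq:energy} gives $\sum_ja_{ij}(\vartheta_i-\vartheta_j)^2\leq C_n\Lambda d^{-\alpha}$. Also $|\nabla\vartheta_i|\leq C/d\leq Cd^{-\alpha/2}$. By the Cauchy--Schwarz inequality, the local part is at most
\[
C_n\Lambda^Cd^{-\gamma-(3+\alpha)/2}\bigl(\sD_\gamma(g)^{1/2}|h|_{3/2}+\sD_\gamma(h)^{1/2}|g|_{3/2}\bigr).
\]
By \eqref{eq:dec1} and \eqref{eq:dec2}, its expectation has double time integral at most
\[
C_nd^{-\gamma-(3+\alpha)/2}\,T_1^{3/2}\,d^{(1-\eta)(\gamma-3/2)}=C_nd^{\alpha-3-\eta(3\alpha/2+\gamma-3/2)}.
\]

\step4{the long pairs}
The pairs in $a^>$ contribute $\sum_{i,j}\Theta(z_i,z_j)g_ih_j$, where $\Theta$ is smooth and satisfies $|\partial_x^l\partial_{x'}^{l'}\Theta|\leq Cd^{-1-\alpha-l-l'}$ for $l,l'\in\{0,1\}$. We expand $\Theta$ to first order in each variable around $(o_F,o_G)$. This bounds the sum by
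\[
Cd^{-1-\alpha}\Bigl(\Bigl|\sum_ig_i\Bigr|+\frac{S_1(g)}d\Bigr)\Bigl(\Bigl|\sum_jh_j\Bigr|+\frac{S_1(h)}d\Bigr).
\]
By \eqref{eq:dec2}, $\int_0^{2T_1}\|S_1(g_u)\|_2\dd u/d\leq C_nd^{\alpha-1-\alpha\eta}$. The mass vanishes if $\alpha\leq1$. If $\alpha>1$, then (H2) gives $\int_0^{2T_1}\|X_u\|_2\dd u\leq Cd^{(\alpha-1)(1-\eta)}$. The long pairs therefore contribute at most $C_nd^{\alpha-3-c\eta}$.

Since $\ve$ is small in terms of $\eta$, the factors $C_n$ are absorbed in all these bounds.
\end{proof}

\section{Correlations of the gaps}\label{sec:gaps}
In this section, the anchor is $z_0$ and all observables are functions of the gaps, so the mass vanishes. We write $F$ for $F_0$, and normalize $[F]_n\leq1$. The gradient of $F$ is supported on the labels $0,\ldots,m$. By Lemma~\ref{lem:rigidity}(1) and \eqref{eq:trunc}, $F/C_n$ is localized at scale $1$.

\subsection{Relaxation}
The first lemma extends the decay to all times.

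\begin{lemma}\label{lem:relax}
Let $f$ be a function of the gaps that is localized at scale $1$. For $R_t\leq n^2$,
\[
\Var[P_tf]\leq C_nR_t^{\alpha-3},\qquad |\Cov[P_tf,H]|\leq C_nR_t^{\alpha/2-1}.
\]
\end{lemma}

\begin{proof}
Proposition~\ref{prop:decay} applies at each time $u$, with $\max(n,R_u)$ in place of $n$. The first bound then follows from $\Var[P_tf]=2\int_t^\infty M_0^2$. Next, an integration by parts gives
\begin{equation}\label{eq:covH}
-\frac{\mathrm d}{\mathrm du}\Cov[P_uf,H]=\E[g_u\cdot\nabla H]=\E[\operatorname{div}g_u].
\end{equation}
By \eqref{eq:gradl1} and \eqref{eq:dyadic}, a dyadic interval contributes at most $C\max(n,R)^{C\ve}R^{\alpha/2-1}$ to the integral of the right side. These bounds are summable.
\end{proof}

By \eqref{eq:chi}, it follows that $|\chi_N(F)|\leq C_n$.

\subsection{The dipole moment}
Let $n=d\leq N/2$, and let $R_*=d^\tau$ and $L=R_*^2$, where $\tau>0$ is small in terms of $s$. By \eqref{eq:dec1}, there is a time $t_*\in[R_*^\alpha,2R_*^\alpha]$ with $\mc D_\gamma(t_*)\leq C_nR_*^{2\gamma-3}$. Define
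\[
Y=\sum_{|i|\leq L}i\,\partial_iP_{t_*}F.
\]
We show that $Y$ determines the low modes, that it concentrates, and that its mean is the susceptibility.

\begin{lemma}\label{lem:dipole}
For $|k|\leq L^{-2}$, we have $\|\hat g_{t_*}(k)+\ii kY\|_2\leq C_n|k|R_*^{-c}$. For $d^{\alpha/2}\leq t\leq d^{2\alpha}/2$, we have $\Var[P_tY]\leq d^{-1/4}$.
\end{lemma}

\begin{proof}
Write $g=g_{t_*}$, take the labels in $(-N/2,N/2]$, and let $\nu=(\gamma-3/2)/2$. Since the mass vanishes, Lemma~\ref{lem:rigidity}(1) gives
\begin{align*}
\frac{|\hat g(k)+\ii kY|}{|k|}&\leq\sum_{|i|\leq L}\bigl(|z_i-z_0-i|+|k||z_i-z_0|^2\bigr)|g_i|+\sum_{|i|>L}|\xi_i|_N|g_i|\\
&\leq C\Lambda^C\bigl(S_{\alpha/2}(g)+S_0(g)+L^{-\nu}S_{1+\nu}(g)\bigr).
\end{align*}
By \eqref{eq:dec2}, the $L^2$ norm of the last line is at most $C_n(R_*^{\alpha/2-1}+R_*^{-\nu})$.

For the second assertion, we regard $Y$ as a new function of the gaps. Since $g$ is a gradient, $\partial_jY=\sum_{|i|\leq L}i\,\partial_ig_j$. Hence
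\[
\E|\nabla Y|_\gamma^2\leq CL^3\mc D_\gamma(t_*)\leq C_nR_*^C.
\]
Moreover, $\|Y\|_4$ is at most a fixed power of $n$, and \eqref{eq:BE} gives $\|\nabla P_uY\|_4\leq u^{-1/2}\|Y\|_4$. For the solution issued from $Y$, \eqref{eq:trunc} thus yields $\mathsf m(u)\leq C_nR_*^C+Cn^{-20}u^{-1/2}$. We apply Lemma~\ref{lem:moment} on $[0,1]$, and find that $P_1Y/(C_nR_*^C)$ is localized at scale $1$. Lemma~\ref{lem:relax} then gives $\Var[P_tY]\leq C_nR_*^Cd^{(\alpha-3)/2}$. This is at most $d^{-1/4}$ for $\tau$ small.
\end{proof}

\begin{lemma}\label{lem:identify}
We have $|\E Y-\chi_N(F)|\leq C_nR_*^{-c}$.
\end{lemma}

\begin{proof}
Let $k=2\pi/N\leq\pi/d$ and $\psi_i=(1-e_i)/(\ii k)$, and let $\Psi(t)=\E[g_t\cdot\psi]$. Lemma~\ref{lem:dipole} and Taylor's formula give
\[
\Psi(t_*)=\E Y+O(C_nR_*^{-c}),\qquad \Psi(0)=\E\sum_iy_i\partial_{y_i}F+O(1/d).
\]
We show that
\begin{equation}\label{eq:Psi}
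\Psi'(t)=s\,\E[g_t\cdot\nabla H]+O\bigl(C_nd^{-\alpha/8}(1+\mc D_\gamma(t)^{1/2})\bigr).
\end{equation}
This suffices. Indeed, by \eqref{eq:covH} and Lemma~\ref{lem:relax}, the first term integrates over $[0,t_*]$ to $s\Cov[F,H]+O(C_nR_*^{\alpha/2-1})$. By \eqref{eq:dec1}, the error integrates to at most $C_nR_*^Cd^{-\alpha/8}$, which is smaller than $R_*^{-1}$ for $\tau$ small.

By \eqref{eq:HS}, $\Psi'=-\mc Q(g,\psi)$. Since $\sum_i\partial_0g_i=0$ and $\gamma>3/2$,
\[
\sum_i\nabla g_i\cdot\nabla\psi_i=\sum_ie_i(\partial_i-\partial_0)g_i=\operatorname{div}g+O\bigl(|k|\Lambda\sD_\gamma^{1/2}\bigr).
\]
The expectation of $\operatorname{div}g$ is $\E[g\cdot\nabla H]$. As $\alpha-1=s$, it remains to show that the expectation of
\[
a(g,\psi)+\alpha\,g\cdot\nabla H=\sum_{i<j}\bigl[V''(z_i-z_j)(\psi_i-\psi_j)+\alpha V'(z_i-z_j)\bigr](g_i-g_j)
\]
is bounded by the error in \eqref{eq:Psi}. We split this sum at the scale $\ell'=d^{1/4}$, with the cutoff of Lemma~\ref{lem:long}.

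Consider the long pairs. By Lemma~\ref{lem:long} and $|\hat g(k)|\leq C|k|S_1(g)$, the terms with $V''$ contribute $O(d^{-\alpha/8}\Lambda S_1(g))$. The terms with $V'$ contribute $\alpha\sum_ig_i\sum_jf(z_i-z_j)$, where $f(x)=V'(x)(1-\zeta(|x|_N/\ell'))$. This function is odd and $|f'|\leq C|x|_N^{-1-\alpha}$. So \eqref{eq:quadrature} gives the same bound, and \eqref{eq:dec2} controls its expectation.

For a short pair, let $x\in[-2\ell',2\ell']$ represent $z_i-z_j$, and let $\mu_{ij}=\min(\br{\xi_i},\br{\xi_j})$. Then $\psi_i-\psi_j=x(1+O(|k|\ell'\mu_{ij}))$. By homogeneity, the term $l=0$ of \eqref{eq:V} cancels exactly in $xV''(x)+\alpha V'(x)$. The other terms contribute $O(|x|N^{-1-\alpha})$, and the regularization contributes $O(\varsigma|x|^{-3/2})$. The bracket is therefore at most
\[
C|k|\ell'\mu_{ij}|x|a_{ij}+C\varsigma|x|^{-3/2}.
\]
We use the Cauchy--Schwarz inequality, \eqref{eq:energy} and $\sum_i\Lambda_i\br{\xi_i}^{2-2\gamma}\leq C\Lambda^2$. The short pairs then contribute at most $C(|k|\ell'^2\Lambda+W^{1/2})\sD_\gamma^{1/2}$. Since $|k|\ell'^2\leq Cd^{-1/2}$ and $\E W\leq N^{-2}$, this proves \eqref{eq:Psi}.
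\end{proof}

\subsection{Proof of Theorem~\ref{thm:gaps} and Corollary~\ref{cor:limit}}
\begin{proof}[Proof of Theorem~\ref{thm:gaps}]
Lemma~\ref{lem:relax} with $n=n_0$ bounds $\Var[F]^{1/2}$ and $|\chi_N(F)|$ by $C[F]_{n_0}$. This proves the bound on $\chi_N(F)$, and \eqref{eq:main} for $d\leq n_0$.

Let $d=n>n_0$. We apply Proposition~\ref{prop:cov} to $F_0$ and $G_d$, with the anchors $z_0$ and $z_d$. Lemma~\ref{lem:rigidity}(1) gives the condition on the anchors and (H1). Condition (H2) holds since the mass vanishes, and Lemma~\ref{lem:relax} gives (H3).

We check (H4). By Proposition~\ref{prop:decay}, $P_{t_*}F/C_n$ is localized at scale $R_*$. For small $\eta$, the frequencies in (H4) lie in the ranges of \eqref{eq:dec3} and of Lemma~\ref{lem:dipole}. Applying \eqref{eq:dec3} from the time $t_*$ gives, in $L^2$,
\[
\hat g_t(k)=-\ii k\,e^{-(t-t_*)\omega(k)}P_{t-t_*}Y+O\bigl(C_n(|k|R_*^{-c}+n^{-20})\bigr).
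\]
By Lemmas~\ref{lem:dipole} and~\ref{lem:identify}, $P_{t-t_*}Y$ differs from $\chi_N(F)$ by $O(C_nR_*^{-c})$ in $L^2$. Also $t_*\omega(k)\leq C(R_*|k|)^\alpha$. Hence (H4) holds with $\chi_F=\chi_N(F)$ and with a constant $c_0(s)>0$ that does not depend on $\eta$. By cyclic symmetry, the same is true for $G_d$. Proposition~\ref{prop:cov} now gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
The gaps have bounded moments, so the covariances of Lipschitz functions converge along the subsequence. Also $K_N(d)\to-\kappa d^{s-2}$. We apply \eqref{eq:main} with the gap as second observable. It shows that the upper and lower limits of $\chi_N(F)$ differ by $O(d^{-\delta})$ for every $d$. Hence $\chi_N(F)$ converges, and we pass to the limit in \eqref{eq:main}.
\end{proof}

\section{The pair correlation function}\label{sec:pair}
Throughout this section, $0<s<1$. The anchors are fixed points of $\T_N$, and $1\leq d\leq N/2$ is real.

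\subsection{Smoothness}
We integrate by parts along a slowly varying displacement of the particles. This is the Mermin--Wagner mechanism; a similar iteration is used for $\mathrm{Sine}_\beta$ in \cite{Ass26}.

\begin{lemma}\label{lem:smooth}
For every $l\geq0$, we have $|\rho_N^{(l)}|\leq C_ld^{1-ls/2}$ on $[d/2,3d/2]$.
\end{lemma}

\begin{proof}
We have $\rho_N=\sum_{j=1}^{N-1}p_j$, where $p_j$ is the density of $z_j-z_0$. Fix $j$, let $\bar\jmath=\min(j,N-j)$, and let $v_i=\zeta(4d_N(i,j)/\bar\jmath)$. The derivative $\partial_v$ along this constant vector satisfies $\partial_v(z_j-z_0)=1$.

The gaps have bounded negative moments, so Jensen's inequality gives $\||z_i-z_{i'}|_N^{-1}\|_p\leq C_p/d_N(i,i')$. For $l\geq2$, \eqref{eq:Vbounds} therefore yields
\[
\|\partial_v^lH\|_p\leq C\sum_{i<i'}\frac{|v_i-v_{i'}|^l}{d_N(i,i')^{s+l}}\leq C\bar\jmath^{\,2-s-l}\leq C\bar\jmath^{\,-ls/2}.
\]
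For even $p$, an integration by parts gives $\E(\partial_vH)^p=(p-1)\E[(\partial_vH)^{p-2}\partial_v^2H]$. By H\"older's inequality, the last bound thus holds for $l=1$ too.

The density $e^{-H}$ vanishes to infinite order at collisions. Hence, for smooth $f$,
\[
\E f^{(l)}(z_j-z_0)=\E\bigl[f(z_j-z_0)\,e^H(-\partial_v)^le^{-H}\bigr].
\]
The weight on the right is a sum of products of derivatives of $H$ of total order $l$, so its $L^2$ norm is at most $C\bar\jmath^{\,-ls/2}$. With $I=[d/2,3d/2]$, it follows that
\[
\|p_j^{(l)}\|_{L^1(I)}\leq C\bar\jmath^{\,-ls/2}\,\PP_N(z_j-z_0\in I)^{1/2}.
\]
If $|j-d|\leq3d/4$, then $\bar\jmath\geq d/4$. Otherwise, the probability is $O((j+d)^{-p})$ for every $p$, by Lemma~\ref{lem:rigidity}(1). Summing over $j$ gives $\|\rho_N^{(l)}\|_{L^1(I)}\leq C_ld^{1-ls/2}$. This bound for $l$ and $l+1$ implies the pointwise bound.
\end{proof}

\subsection{A Poincar\'e inequality}
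The next inequality does not require the mass to vanish.

\begin{lemma}\label{lem:poincare}
If $f\in H^1$ is invariant under shifts of the labels, then $\Var[f]^{1/2}\leq C\|\Lambda^CS_{s/2+\ve}(\nabla f)\|_2$.
\end{lemma}

\begin{proof}
Label the particles so that $o=z_0+uy_0$ with $0\leq u<1$. Then $u$ is uniform and independent of the gaps, whose law has energy $H-\log y_0$. The variance of $f$ is at most the sum of its mean conditional variances in $u$ and in the gaps. The first one is at most $\E[y_0^2S_0(\nabla f)^2]$.

The Hessian of $H-\log y_0$ dominates $a$, so \eqref{eq:BL} applies to the second one. At fixed $u$, the variation $v_{i+1}-v_i$ of the gaps moves $z_i$ by $v_i-v_0-u(v_1-v_0)$. If $a(v,v)\leq1$, this displacement is at most $\mc R_i^{1/2}+\mc R_1^{1/2}$. Lemma~\ref{lem:rigidity}(1) concludes the proof.
\end{proof}

\subsection{The mass of a band-limited statistic}
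Let $n=d\geq n_0$ and $r=d^{s/2-\eta}$, with $\eta\leq s/4$. Consider
\[
F=\sum_i\phi_r(z_i-o).
\]
The intensity of the gas is $1$, so $M_\sigma(0)^2=\int\br x^{2\sigma}\phi_r'(x)^2\dd x\leq Cr^{2\sigma-3}$. Also $|\nabla F|\leq C\Lambda$. Hence $F/C$ is localized at scale $R_0=r$. Its initial mass is $X_0=\sum_i\phi_r'(\xi_i)$.

\begin{lemma}\label{lem:mass}
There exists $c_1(s)>0$ such that, for $\eta$ small and $\ve$ small in terms of $\eta$,
\[
R_t(1+R_t/N)\|X_t\|_2\leq d^{-c_1}\qquad\text{for }t\leq T=d^{\alpha(1+\eta)}.
\]
\end{lemma}

\begin{proof}
We study $f=rX_0$ as a new observable, and mark its quantities with a superscript $f$. It has mean zero, $f/C$ is localized at scale $r$, and $X_t=r^{-1}P_tf$.

The function $f$ is a linear combination of the $\sum_ie^{\ii kz_i}$ with $|k|\leq1/r$. Each of these is an eigenfunction, with eigenvalue $\ii k$, of the skew-adjoint operator $\sum_i\partial_i$, which commutes with $P_t$. By orthogonality, we obtain Bernstein's inequality
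\begin{equation}\label{eq:bernstein}
\|X_t^f\|_2\leq r^{-1}\|P_tf\|_2=\|X_t\|_2.
\end{equation}

\step1{an initial gain}
Let $\nu=\delta_0/2\leq(1-\alpha/2)/2$ and $R_*=r^{1+\nu}$. By \eqref{eq:quadrature}, $\|X_t\|_2\leq\|X_0\|_2\leq Cr^{\alpha/2-2}$. Hence
\begin{equation}\label{eq:early}
R_t\|X_t^f\|_2\leq R_t\|X_t\|_2\leq Cr^{-\nu}\qquad\text{for }R_t\leq CR_*.
\end{equation}
So Proposition~\ref{prop:decay} applies to $f$ in this range. Choose $t_*\in[R_*^\alpha,2R_*^\alpha]$ with $\mc D_0^f(t_*)\leq C_nR_*^{-3-\alpha}$, and let $\ell'=R_*r^{-\nu/5}$. For $|k|\leq1/\ell'$, \eqref{eq:quadrature} gives
\[
\hat g_0^f(k)=-rk^2\hat\phi(rk)+O(\Lambda r^{\alpha/2-2}).
\]
There is no term of order $k$, since $f$ has no dipole moment at leading order. By \eqref{eq:dec3}, we get $\|\hat g^f_{t_*}(k)\|_2\leq C_nr^{-4\nu/5}/\ell'$. Lemma~\ref{lem:plancherel} at the scale $\ell'$ now gives
\[
M_0^f(t_*)^2\leq C_nR_*^{-3}\bigl(r^{-\alpha\nu/5}+r^{-\nu}+\ell'^{\,\alpha/2-1}\bigr)\leq C_nR_*^{-3}r^{-\nu/5}.
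\]
Fix an admissible exponent $\gamma'<\gamma$, and interpolate between this bound and \eqref{eq:dec1}. We find $c=c(s)\in(0,\nu)$ such that $r^cP_{t_*}f/C_n$ is localized at scale $R_*$, for the exponent $\gamma'$.

\step2{absorbing the mass}
Let $\bar R=d^{1-4\eta/s}$, so that $\bar R^{s/2}/r=d^{-\eta}$. Let $\bar b$ be the supremum of $R_t\|X_t\|_2$ over the times $t\geq t_*$ with $R_t\leq\bar R$. We apply Proposition~\ref{prop:decay} from the time $t_*$, with the exponent $\gamma'$, and bound the mass of $f$ by \eqref{eq:bernstein}. Together with Lemma~\ref{lem:poincare}, this gives, at these times,
\[
\|P_tf\|_2\leq C_n(r^{-c}+\bar b)R_t^{s/2-1}.
\]
Multiplying by $R_t/r$ yields $\bar b\leq C_nd^{-\eta}(r^{-c}+\bar b)$. Since $\ve$ is small in terms of $\eta$, it follows that $\bar b\leq r^{-c}$.

\step3{later times}
The norm $\|X_t\|_2$ is nonincreasing. For $\bar R\leq R_t\leq R_T$, we therefore have
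\[
R_t(1+R_t/N)\|X_t\|_2\leq Cd^{2\eta+4\eta/s}r^{-c}.
\]
Here $r\geq d^{s/4}$, and $c$ does not depend on $\eta$. With \eqref{eq:early} and Step~2, this proves the lemma for small $\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pair}}
For bounded distances, the estimate follows from Lemma~\ref{lem:smooth} with $l=0$. Let $d\geq n_0$, and let $F$ and $G$ be the statistics above with the anchors $0$ and $d$. We check the conditions of Proposition~\ref{prop:cov}.

Condition (H1) holds because $\phi$ is a Schwartz function and $r\leq d^{1/2}$. Lemma~\ref{lem:mass} gives (H2). Lemma~\ref{lem:poincare} and \eqref{eq:dec2} give (H3). For $|k|\leq1/(2r)$, we apply \eqref{eq:quadrature} to $(e^{-\ii kx}-1)\phi_r'(x)$, and obtain
\[
\hat g_0(k)=X_0+\ii k+O(\Lambda|k|r^{\alpha/2-1}).
\]
By \eqref{eq:dec3} and Lemma~\ref{lem:mass}, (H4) then holds with $\chi_F=-1$ and with a constant $c_0(s)$ independent of $\eta$. The same is true for $G$. Therefore
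\begin{equation}\label{eq:smoothed}
\Cov[F,G]=K_N(d)+O(d^{s-2-c\eta}).
\end{equation}

It remains to remove the smoothing. Let $\Phi=\phi*\phi$ and $\Phi_r(x)=r^{-1}\Phi(x/r)$ on $\R$, and extend $\rho_N$ periodically. Then
\[
\Cov[F,G]=\int_\R\Phi_r(x)\rho_N(d-x)\dd x-1+\sum_{l\in\Z}\Phi_r(d+lN).
\]
The last sum is $O(d^{-10})$. So is the part of the integral with $|x|\geq d/2$, since $\int_{-L}^L\rho_N\leq CL$ for $L\geq1$ by Lemma~\ref{lem:rigidity}(2). On $|x|\leq d/2$, we expand $\rho_N$ to order $l$ around $d$. Since $\hat\Phi=1$ near $0$, the function $\Phi$ has integral $1$ and all its higher moments vanish. By Lemma~\ref{lem:smooth}, the integral is thus
\[
\rho_N(d)+O\bigl(d^{-10}+r^ld^{1-ls/2}\bigr)=\rho_N(d)+O\bigl(d^{-10}+d^{1-l\eta}\bigr).
\]
We take $l\geq11/\eta$. With \eqref{eq:smoothed}, this proves the estimate in finite volume.

Finally, the point processes converge locally in total variation to $\mathrm{Riesz}_{s,\beta}$ \cite[Theorem~3]{Bou22}, and their local counts have bounded moments. Hence $\rho_N$ converges weakly to $\rho$. By Lemma~\ref{lem:smooth}, the convergence is locally uniform on $|x|\geq1$. Letting $N\to\infty$ gives the second assertion.\qed

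\end{document}
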